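\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\e{\varepsilon}
\def\p{\partial}
\def\ol{\overline}
\def\wt{\widetilde}
\def\ord{\operatorname{ord}}
\def\Res{\operatorname{Res}}

\begin{document}

\title[Non-positive curvature and Lang's conjecture]
{Non-positive holomorphic sectional curvature and Lang's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Zariski closure of a uniformly recurrent Brody curve in a projective variety is special and has Kodaira dimension at most zero. Hence the Green-Griffiths conjecture holds for such curves on every variety of general type, in every dimension. As an application, we prove Lang's conjecture for projective manifolds which carry a Hermitian metric of non-positive holomorphic sectional curvature: such a manifold is Kobayashi hyperbolic if all of its subvarieties are of general type.
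\end{abstract}

\maketitle

\section{Introduction}

This paper concerns entire curves in a projective manifold $M$ with a Hermitian metric $h$ such that
\begin{equation}\label{e-H}
H\le 0,
\end{equation}
where $H$ is the holomorphic sectional curvature of the Chern connection. The background is the comparison of three notions of negativity:
\begin{enumerate}
\item[(i)] $M$ has a metric with $H<0$.
\item[(ii)] $M$ is Kobayashi hyperbolic. By Brody \cite{Brody}, this means that every holomorphic map $\C\to M$ is constant.
\item[(iii)] Every irreducible subvariety of $M$ of positive dimension, including $M$, is of general type.
\end{enumerate}

The Schwarz lemma shows that (i) implies (ii). The passage from negativity to positivity of the canonical bundle is now well understood. For curvature conditions we refer to Wu-Yau \cite{WuYau}, Tosatti-Yang \cite{TosattiYang}, Diverio-Trapani \cite{DiverioTrapani}, Chu-Lee-Tam \cite{ChuLeeTam} and Wan \cite{Wan}. It was recently proved that (ii) alone makes $K_M$ ample \cite{OpenAI,QinTian}.

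Much less is known in the opposite direction. Lang \cite{Lang} conjectured that (iii) implies (ii). This would follow from the conjecture of Green and Griffiths \cite{GreenGriffiths} that no entire curve is Zariski dense in a variety of general type. Our first result proves Lang's conjecture under the condition \eqref{e-H}.

\begin{thm}\label{t-main-1}
Let $M$ be a projective manifold with a Hermitian metric satisfying \eqref{e-H}.
\begin{enumerate}
\item[{\bf(a)}] If $M$ is not Kobayashi hyperbolic, then it contains an entire curve of constant nonzero speed whose Zariski closure is special and has Kodaira dimension at most zero.
\item[{\bf(b)}] If $M$ satisfies {\rm (iii)}, then $M$ is Kobayashi hyperbolic.
\end{enumerate}
\end{thm}

Recall that a projective manifold is special in the sense of Campana \cite{Campana} if no invertible subsheaf of $\Omega^p$, $p>0$, has Iitaka dimension $p$. For a singular variety, this notion and the Kodaira dimension refer to a resolution.

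For submanifolds of abelian varieties, which satisfy \eqref{e-H}, Theorem \ref{t-main-1} is due to Green \cite{Green}. In that case the curves of constant speed are straight lines, and the group law identifies their Zariski closures. These examples also show that \eqref{e-H} together with ampleness of $K_M$ does not imply hyperbolicity. In Theorem \ref{t-main-1} the metric need not be K\"ahler or real analytic. In particular it covers the twisted condition $\mathcal C_{0,1}+\sqrt{-1}\p\bar\p\phi\le0$ of \cite{ChuLeeTam}, which is \eqref{e-H} for the metric $e^{-\phi}h$.

Theorem \ref{t-main-1} follows from a result with no curvature assumption. A \emph{Brody curve} in a projective variety is an entire curve with bounded derivative. Its translates $f(\cdot+a)$, $a\in\C$, have compact closure in the topology of locally uniform convergence. We call $f$ \emph{uniformly recurrent} if this closure is a minimal set for the action of $\C$. Doubly periodic and almost periodic curves are examples, and every Brody curve has a uniformly recurrent curve in the closure of its translates.

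\begin{thm}\label{t-main-2}
Let $f$ be a nonconstant uniformly recurrent Brody curve in a projective variety, and let $Z$ be a projective resolution of its Zariski closure. Then every invertible subsheaf of $(\Omega^1_Z)^{\otimes p}$, $p>0$, has Iitaka dimension at most zero. In particular, $Z$ is special and $\kappa(Z)\le0$.
\end{thm}

The known cases of the Green-Griffiths conjecture allow all entire curves but restrict the variety. They include subvarieties of abelian varieties \cite{Bloch,Ochiai,Kawamata}, varieties of maximal Albanese dimension \cite{Yamanoi} and surfaces with $c_1^2>c_2$ \cite{McQuillan}. On an arbitrary variety of general type, Demailly \cite{Demailly} proved that entire curves satisfy algebraic differential equations. Theorem \ref{t-main-2} restricts the curve instead, and gives algebraic degeneracy on every variety of general type. We do not prove either conjecture in full. Corollary \ref{c-constant} describes the Brody curves which remain to be excluded in Lang's conjecture.

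We now describe the proof and the sources of its ideas. As in Gromov \cite{Gromov} and Tsukamoto \cite{Tsukamoto}, we regard Brody curves as a dynamical system. An invariant measure gives a product formula and a residue inequality on the differential field generated by $f$. So this field is an adelic curve in the sense of \cite{ChenMoriwaki}, and its spaces of differentials have degrees. We must show that the part $\cP$ of positive degree is zero. By a slope argument familiar from \cite{CampanaPaun}, $\cP$ is integrable. We prove that it has finite dimension by counting the leading terms of Demailly's jet differentials, in the manner of Okounkov bodies \cite{LazarsfeldMustata}. Then $\cP$ carries a connection along the curve, and we compute its degree by residues, as McQuillan \cite{McQuillan} did for foliations on surfaces. In place of a resolution of the singularities of the foliation, we control the residues by an auxiliary polynomial of Schneider-Lang type, compare \cite{Bost}.

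Section \ref{s-degree} sets up the theory of degrees. Section \ref{s-jets} contains the estimate obtained from jet differentials, and Section \ref{s-formal} treats the singular points. Theorem \ref{t-main-2} is proved in Section \ref{s-cotangent} and Theorem \ref{t-main-1} in Section \ref{s-applications}.

\section{On degrees along a minimal set}\label{s-degree}

Fix a nonconstant uniformly recurrent Brody curve in $\mathbb P^N$, and let $\cM$ be the closure of its translates. Every closed invariant subset of $\cM$ is empty or equal to $\cM$. Fix an invariant probability measure $\mu$ on $\cM$. Its support is $\cM$. Fix also a countable algebraically closed field $\Bbbk\subset\C$, and affine coordinates $x_1,\dots,x_N$ such that the curve does not lie at infinity.

The curves of $\cM$ which satisfy a given algebraic differential equation form a closed invariant subset. Hence the functions $x_i\circ f$ generate the same differential field $(K,D)$ over $\Bbbk$ for all $f\in\cM$. We write $g_f$ for the meromorphic function defined by $g\in K$ and $f\in\cM$, so that $(Dg)_f=g_f'$. The field $K$ is countable and is the union of the fields
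$$K_k=\Bbbk(D^jx_i: j\le k).$$

Each $f\in\cM$ defines a valuation $v(g)=\ord_0g_f$ of $K$. We call $f$ a \emph{place} if $v$ is nontrivial. We usually denote a place by $v$, and its valuation ring by $\cO_v$. Clearly $D\cO_v\subset\cO_v$, and $v(D^{e-1}g)=1$ if $v(g)=e>0$. Each curve has only countably many translates which are places. By invariance of $\mu$, there is a measure $\nu$ on the set of places such that
\begin{equation}\label{e-nu}
\int_\cM\sum_{a\in U}\psi(f(\cdot+a))\,d\mu(f)=\operatorname{area}(U)\int\psi\,d\nu
\end{equation}
for every disc $U$ and every Borel function $\psi\ge0$ supported on the places.

\begin{lma}\label{l-residue}
\begin{enumerate}
\item[{\bf(a)}] For $g\in K^*$, the number of zeros and poles of $g_f$ in a disc of radius one, counted with multiplicity, is bounded independently of $f$ and the disc.
\item[{\bf(b)}] Let $\theta\in K$, and let $\psi$ be a Borel function on the places with $|\psi|\le\sum_i|v(g_i)|$ for finitely many $g_i\in K^*$. If $\operatorname{Re}\Res_0\theta_f\ge\psi(f)$ at almost every place, then $\int\psi\,d\nu\le0$.
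\item[{\bf(c)}] $\int v(g)\,d\nu=0$ for all $g\in K^*$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $\theta\in K$ as a quotient of differential polynomials in the $x_i$. For each $f\in\cM$ there is a circle about $0$, of radius between $1$ and $2$, on which the $x_i$ are finite and the denominator has no zero. The same circle works for all nearby curves. By compactness and invariance of $\cM$, there is $C$ such that for all $f\in\cM$ and $a\in\C$ we have $|\theta_f|\le C$ on some circle about $a$ of radius between $1$ and $2$.

For {\bf(a)} we may assume that $g$ is a differential polynomial. By compactness, the number of intersections of $f$ with the hyperplane at infinity in a disc of radius $2$ is bounded. This bounds the number of poles of $g_f$. The argument principle, on the circles chosen for $\theta=Dg/g$, then bounds the number of zeros.

For {\bf(b)}, let $U$ be the union of the discs bounded by the chosen circles about the points $a\in\mathbb Z[\sqrt{-1}]$ with $|a|\le T$. It lies between the discs of radii $T-1$ and $T+2$ about $0$, and $\p U$ has length $O(T)$. So the sum of the residues of $\theta_f$ in $U$ is $O(T)$. Using {\bf(a)}, we get $\sum_{|a|<T}\psi(f(\cdot+a))\le CT$ for almost every $f$. Now integrate, apply \eqref{e-nu} and let $T\to\infty$. Part {\bf(c)} is the case $\theta=\pm Dg/g$.
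\end{proof}

Let $E$ be a $K$-vector space with basis $e_1,\dots,e_p$, and let $B_v$ be an $\cO_v$-submodule which spans $E$. Put
\begin{equation}\label{e-bj}
b_j=\sup\Big\{v(g): g^{-1}e_j\in B_v+\sum_{i<j}Ke_i\Big\},\qquad \ord B_v=\sum_jb_j.
\end{equation}
The order is finite exactly when $B_v$ is a \emph{lattice}, that is, finitely generated. In this case $B_v$ has a basis of elements $g_j^{-1}e_j+\sum_{i<j}a_{ij}e_i$ with $v(g_j)=b_j$. For a family $B=(B_v)$ we define
$$\deg(E,B)=\int\ord B_v\,d\nu.$$
By Lemma \ref{l-residue}{\bf(c)} this does not depend on the basis. Subspaces of $E$ are equipped with their intersections with $B_v$, and quotients with the images of $B_v$. The degree is then additive.

A \emph{model} is a smooth projective $\Bbbk$-variety whose function field is one of the $K_k$. Every place has a center on every model. The stalks of a vector bundle at the centers give a family of lattices, and we call such families \emph{algebraic}. For them, $|b_j|$ is bounded by a finite sum $\sum|v(g_i)|$. By passing to higher models, one sees that subspaces, quotients and finite sums of algebraic families are algebraic.

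Every family below is the union of an increasing sequence of algebraic ones. Its degree is the limit of their degrees, and lies in $(-\infty,+\infty]$. If it is finite, then almost all $B_v$ are lattices, the $b_j$ are integrable, and the degrees of the subspaces of $E$ are bounded above. For the last assertion, reduce to the algebraic case and embed the bundle in a direct sum of copies of a line bundle.

We say that $E$ is \emph{positive} if there is $c>0$ with $\deg Q\ge c\dim Q$ for all quotients $Q$, and \emph{non-positive} if all its subspaces have degree at most zero. A linear map is \emph{integral} if it respects the given modules. Positivity, with the same constant $c$, is preserved by extensions and by images under integral maps. An integral map from a positive space to a non-positive one vanishes. If $E$ fails to be non-positive, then a subspace of positive degree and of least dimension is positive.

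\begin{lma}\label{l-tensor}
The tensor product of two non-positive algebraic families is non-positive.
\end{lma}

\begin{proof}
Given a subspace of the tensor product, choose a model $Y$ on which the two factors are vector bundles and the subspace is a subbundle. The degree is a linear form on $\operatorname{Pic}Y$ which is non-negative on effective divisors. Hence it is given by a movable curve class $\alpha$. For a subsheaf of either factor, $c_1\cdot\alpha$ is at most the degree of the subspace which it spans. So both factors have maximal $\alpha$-slope at most zero. This remains true over $\C$, since the maximal destabilizing subsheaf is defined over $\Bbbk$. The lemma follows because the maximal slope with respect to a movable class is additive under tensor products \cite[Section 4]{GKP}.
\end{proof}

We apply this to the space of differentials $\Omega=\Omega_{K/\Bbbk}$. It is the union of the finite dimensional subspaces $E_k=K\,dK_k$. A model $Y$ of $K_k$ defines lattices $\Omega_{Y,v}\subset E_k$, and their union over all models is
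$$\Lambda_v=\cO_v\,d\cO_v\subset\Omega.$$
The Lie derivative
$$L(a\,dg)=Da\,dg+a\,d(Dg)$$
preserves $\Lambda_v$. More precisely, for every model $Y$ of $K_k$ there is a model $Y'$ of $K_{k+1}$ with
\begin{equation}\label{e-prolong}
\Omega_{Y,v}+L\Omega_{Y,v}\subset\Omega_{Y',v}\quad\text{for all }v.
\end{equation}
Indeed, cover $Y$ by finitely many charts, and choose $Y'\to Y$ so that $Dg$ is a morphism to $\mathbb P^1$ for each coordinate $g$ of each chart.

The operator $L$ induces $K$-linear surjections $E_k/E_{k-1}\to E_{k+1}/E_k$. So there is $k_1\ge1$ such that they are bijective for $k\ge k_1$. We use them to identify these quotients with one space $G$, of dimension $r\ge0$. Let $\sigma_k:E_k\to G$ be the projection, so that $\sigma_{k+1}L=\sigma_k$. Define
$$\Gamma_v=\bigcup_{k\ge k_1}\ \bigcup_{Y}\sigma_k(\Omega_{Y,v}),$$
where $Y$ runs over the models of $K_k$. By \eqref{e-prolong} the union is directed, so $\deg(G,\Gamma)$ is the limit of the degrees $\deg(G,\sigma_k\Omega_Y)$.

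Finally, let $k\ge k_1$ and let $u_1,\dots,u_r$ be a transcendence basis of $K_k$ over $K_{k-1}$. Let $\p_1,\dots,\p_r$ be the dual derivations of $K_k$ over $K_{k-1}$. Let $\p_0$ be the derivation of $K_k$ which equals $D$ on $K_{k-1}$ and kills the $u_i$. Then
\begin{equation}\label{e-D}
Dg=\p_0g+\sum_{i=1}^r(Du_i)\,\p_ig\qquad (g\in K_k).
\end{equation}

\section{Leading terms of jet differentials}\label{s-jets}

In this section we fix a subspace $\cP\subset\Omega$ such that
\begin{equation}\label{e-integrable}
L\cP\subset\cP,\qquad d\cP\subset\cP\wedge\Omega.
\end{equation}
Let $\ol E_k$ and $\ol\Lambda_v$ be the images of $E_k$ and $\Lambda_v$ in $\Omega/\cP$. The subspaces $\sigma_k(\cP\cap E_k)$ of $G$ increase with $k$. Choose $k_2\ge k_1$ so that they are equal to a fixed subspace $S$ for $k\ge k_2$. For such $k$ we have $\ol E_k/\ol E_{k-1}=G/S$. Let $\Gamma'_v$ be the increasing union of the images of $\ol\Lambda_v\cap\ol E_k$ in $G/S$. Our aim is the following estimate.

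\begin{prop}\label{p-key}
Suppose that $\ol\Lambda_v\cap\ol E_k$ is a lattice for all $k$ and almost all $v$. Then
$$\deg(G,\Gamma)\le\deg(G/S,\Gamma').$$
In particular, taking $\cP=\Omega$, we have $\deg(G,\Gamma)\le0$.
\end{prop}

The case $\cP=\Omega$ is close to Demailly's results for singular directed manifolds. We will use only the following nonsingular case of his theorem. Let $Y$ be a projective manifold of dimension $n$, and let $\cE=\cE_{\ell,m}$ be its bundle of Green-Griffiths jet differentials of order $\ell$ and weight $m$. In local coordinates $y_j$, its sections are the polynomials in the derivatives $y_j^{(s)}$, $1\le s\le\ell$, which are homogeneous of weight $m$ when $y_j^{(s)}$ has weight $s$. Put
$$\rho=\operatorname{rank}\cE,\qquad \lambda_\ell=1+\frac12+\dots+\frac1\ell,\qquad a=\frac{m\lambda_\ell}{n\ell}.$$

\begin{thm}[Demailly {\cite[Section 2]{Demailly}}]\label{t-Demailly}
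Let $\Theta$ be a $\mathbb Q$-divisor on $Y$ such that $K_Y+\Theta$ is ample. There is $c_0>0$, independent of $\ell$ and $m$, such that
$$h^0(Y,\cE(a\Theta))\ge c_0\,\rho\,a^n$$
whenever $\ell$ is large and $m$ is sufficiently large and divisible in terms of $\ell$.
\end{thm}

We may assume that $\deg(G/S,\Gamma')$ is finite. Choose $w_1,\dots,w_r\in K_{k_2}$ such that the $dw_i$ give a basis of $G$ and the first $p$ of them give a basis of $G/S$. For $i>p$ choose $\omega_i\in\cP\cap E_{k_2}$ whose class in $G$ is that of $dw_i$ plus a combination of $dw_1,\dots,dw_p$. Each $\omega_i$ is a finite sum of terms $\phi\,dx$ with $x\in K_{k_2}$ and $\phi\in K$.

Fix $k>k_2$ so large that all these $\phi$ lie in $F=K_k$. Fix a model $Y$ of $F$, and let $n=\dim Y$. It suffices to bound $\deg(G,\sigma_k\Omega_Y)$. Put
$$u_i=D^{k-k_2}w_i,\qquad u_{i,s}=D^su_i,\qquad R=F[u_{i,s}:1\le i\le r,\ s\ge1].$$
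The $u_{i,s}$ are algebraically independent over $F$, and we give $u_{i,s}$ the weight $s$. By \eqref{e-D}, $D$ preserves $R$ and raises the weight by at most one.

Choose a transcendence basis $y_1,\dots,y_{n-r}$ of $K_{k-1}$ with $Dy_1\ne0$, and put $y_{n-r+i}=u_i$. Let $A$ be a very ample effective divisor on $Y$. Let $\Delta\supset A$ be a divisor outside of which the $y_j$ are \'etale coordinates and the finitely many $\p_i$, $\phi$ and $D^{k-k_2}x$ are regular. The elements of $R$ which we meet have coefficients regular outside $\Delta$. Their \emph{pole order} is the largest pole order of a coefficient along $\Delta$. By \eqref{e-D}, $D$ raises the pole order by at most a constant. Below, $C$ denotes constants independent of $\ell$ and $m$.

The forms $du_{j,s}$ with $j\le p$ and $s\ge1$ are a basis of $\Omega/(\cP+E_k)$. Let $\xi_{j,s}$ be the dual derivations of $K$. Note that $\xi_{j,s}$ kills $K_{k+s-1}$.

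\begin{lma}\label{l-xi}
The derivations $\xi_{j,s}$ commute and preserve $R$, and $\xi_{j,s}$ lowers the weight by at least $s$. On polynomials in the $u_{i,t}$ with $t\le\ell$, it raises the pole order by at most $C\ell^2$.
\end{lma}

\begin{proof}
The bracket of two of them kills $F$ and all $u_{j,s}$ with $j\le p$. It annihilates $\cP$ by \eqref{e-integrable}. Hence it is zero.

Let $i>p$ and $t\ge1$. Modulo $E_k$, the form $L^{k-k_2+t}\omega_i\in\cP$ is an integer combination of terms $D^q\phi\;d(D^{t-q}x^*)$ with $0\le q<t$ and $x^*=D^{k-k_2}x\in F$. Expand it in the $du_{i',t'}$. The coefficient of $du_{i',t'}$ lies in $R$, and has weight at most $t-t'$ and pole order at most $Ct$. The part with $t'=t$ is $du_{i,t}$ plus a combination of $du_{1,t},\dots,du_{p,t}$. Since $\xi_{j,s}$ annihilates this form, induction on $t$ shows that $\xi_{j,s}u_{i,t}$ lies in $R$, and has weight at most $t-s$ and pole order at most $Ct^2$.
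\end{proof}

Fix a small rational $\e>0$. Put $\Theta=\e A-K_Y$, where $K_Y$ is the divisor of $dy_1\wedge\dots\wedge dy_n$. By Lemma \ref{l-residue}{\bf(a)}, the valuations of the local equations of $\Delta$ are bounded. So we can fix an integer $s_0$ with $\e s_0>12n+4$ such that every place centered on $\Delta$ has an element of valuation one in $K_{k+s_0}$. Let $\ell>s_0$. We order the pairs $(j,s)$ first by $s$ and then by $j$.

Let $\Phi$ be a nonzero rational section of $\cE(a\Theta)$, viewed as a polynomial over $F$ in the $y_j^{(s)}$. We define its leading term in three steps.
\begin{enumerate}
\item Expand $\wt\Phi(\eta)=\Phi(D^sy_j+\eta_{j,s})\in R[\eta]$. Order the monomials $\eta^\gamma$ first by $|\gamma|_0=\sum_j\sum_{s\le s_0}\gamma_{j,s}$, and then lexicographically, starting from $\gamma_{1,1}$. Let $c\,\eta^\gamma$ be the smallest nonzero term.
\item Go through the pairs $(j,s)$ with $j\le p$ and $s_0<s\le\ell$ in decreasing order. Starting from $c$, apply each $\xi_{j,s}$ as many times as possible without getting zero. The result $c'=\xi^\beta c$ is killed by all these derivations.
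\item Reduce $c'$ modulo the ideal $I$ generated by the $u_{j,s}$ with $j\le p$ and $s>s_0$. Let $c''u^{\beta'}$, with $c''\in F$, be the lexicographically largest term of the result.
\end{enumerate}
The reduction in the last step is nonzero, because $\sum u_{j,s}\xi_{j,s}$ kills $c'$ and acts on $I^q/I^{q+1}$ as multiplication by $q$. We call $(\gamma,\beta,\beta')$ the \emph{exponent} of $\Phi$. Its total weight is at most $m$. Write $|\gamma_j|=\sum_s\gamma_{j,s}$ and $|\beta_j|=\sum_s\beta_{j,s}$.

Let $b_j$ be the numbers \eqref{e-bj} for $\Omega_{Y,v}$ in the basis $dy_1,\dots,dy_n$, and let $b_j'$ be those for $\Gamma'_v$ in the basis $du_1,\dots,du_p$. Let $v(\Theta)$ be the valuation of a local equation of $\Theta$.

\begin{lma}\label{l-leading}
\begin{enumerate}
\item[{\bf(a)}] $\gamma_{1,1}=0$, and $\gamma_{j,s}=0$ for $j>n-r$.
\item[{\bf(b)}] If $\Phi$ is a global section, then for almost every $v$,
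$$v(c')\ge-a\,v(\Theta)-\sum_{j\le n-r}|\gamma_j|\,b_j-\sum_{j\le p}|\beta_j|\,b_j'.$$
\end{enumerate}
\end{lma}

\begin{proof}
{\bf(a)} Let $j=n-r+i$, and let $\delta=\p/\p u_{i,s}$ act on the coefficients of $\wt\Phi$. Then
$$\delta\wt\Phi=\frac{\p\wt\Phi}{\p\eta_{j,s}}+\sum_{j'}\sum_{s'>s}\delta(D^{s'}y_{j'})\frac{\p\wt\Phi}{\p\eta_{j',s'}}.$$
Suppose $\gamma_{j,s}>0$, and compare the coefficients of $\eta^\gamma/\eta_{j,s}$. This monomial is smaller than $\eta^\gamma$, and so is its product with any variable later than $\eta_{j,s}$. We obtain $0=\gamma_{j,s}c$, a contradiction. Since $Dy_1\ne0$, the same comparison in Euler's relation
$$\sum_{j,s}s\,(D^sy_j+\eta_{j,s})\frac{\p\wt\Phi}{\p\eta_{j,s}}=m\wt\Phi$$
gives $\gamma_{1,1}=0$.

{\bf(b)} Expand $\Phi$ in the same way using regular coordinates at the center of $v$. Their derivatives lie in $\cO_v$, so all coefficients have valuation at least $-a\,v(\Theta)$. This remains true after a change of variables in $GL_n(\cO_v)$. We pass in this way to a basis $g_j^{-1}dy_j+\sum_{i<j}a_{ij}dy_i$ of $\Omega_{Y,v}$, where $v(g_j)=b_j$. By the chain rule, the new variable with index $(j,s)$ is $g_j^{-1}\eta_{j,s}$ plus a polynomial without constant term in the earlier $\eta$'s. All monomials of this polynomial are larger than $\eta_{j,s}$. So the smallest term in the new variables has the same exponent $\gamma$, and its coefficient is $c\prod g_j^{|\gamma_j|}$. Hence
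\begin{equation}\label{e-first}
v(c)\ge-a\,v(\Theta)-\sum_j|\gamma_j|\,b_j=:-e.
\end{equation}

If the center of $v$ is not on $\Delta$, then $v(c')\ge0$, $v(\Theta)=b_j=0$ and $b_j'\ge0$, and we are done. Otherwise choose $\pi\in K_{k+s_0}$ with $v(\pi)=1$. It is killed by all $\xi_{j,s}$ with $s>s_0$.

Fix such a pair $(j,s)$. By the definition of $b'_j$, the linear form $\pi^{b'_j}\xi_{j,s}$ takes values in $\cO_v$ on
$$\ol\Lambda_v\cap\Big(\ol E_{k+s-1}+\sum_{i\le j}K\,du_{i,s}\Big).$$
The lattice cut out by $\ol\Lambda_v$ on a finite dimensional subspace is a direct summand of the one cut out on any larger subspace. So this restriction extends, step by step, to a linear form $\ol\Lambda_v\to\cO_v$. The extension is a derivation $\wt\xi_{j,s}$ of $K$ which preserves $\cO_v$. It differs from $\pi^{b_j'}\xi_{j,s}$ by a locally finite combination of the $\xi_{j',s'}$ with $(j',s')>(j,s)$.

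Now repeat the second step, starting from $\pi^ec\in\cO_v$ and using $\wt\xi_{j,s}$ in place of $\xi_{j,s}$. Whenever $\wt\xi_{j,s}$ is applied, the element at hand is killed by all later $\xi_{j',s'}$, because the $\xi$'s commute. So the result is $\pi^{e+\sum|\beta_j|b_j'}c'$, and it lies in $\cO_v$.
\end{proof}

\begin{lma}\label{l-count}
For suitable $\ell$ and $m$, there is a nonzero global section $\Phi$ of $\cE(a\Theta)$ such that $|\gamma_j|$ for $j\le n-r$ and $|\beta_j|$ for $j\le p$ all differ from $a$ by at most $2\e a$.
\end{lma}

\begin{proof}
Let $\mathcal A$ be the set of arrays $(\alpha_{j,s})_{j\le n,\,s\le\ell}$ of non-negative integers with $\sum s\alpha_{j,s}=m$. It has $\rho$ elements. By Lemma \ref{l-leading}{\bf(a)}, the exponents inject into $\mathcal A$: put $\gamma$ in the first $n-r$ rows and $\beta+\beta'$ in the last $r$ rows, and use the entry $\alpha_{1,1}$ to make the weight equal to $m$.

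Give $\mathcal A$ the uniform probability. Let $W_{j,s}$ be independent exponential random variables of mean one, with sum $W$. As $m\to\infty$, the array $(s\alpha_{j,s}/m)$ becomes uniformly distributed on a simplex. Thus the joint law of the $\alpha_{j,s}/a$ tends to that of
$$\frac{n\ell}{W}\cdot\frac{W_{j,s}}{s\lambda_\ell}.$$
The factor $n\ell/W$ has bounded moments as $\ell\to\infty$, and its deviations from $1$ have exponentially small probability. For $t=\pm s_0/2$ we have
$$\mathbb E\exp\Big(t\sum_{s>s_0}\frac{W_{j,s}-1}{s}\Big)\le\exp\Big(\sum_{s>s_0}\frac{t^2}{s^2}\Big)\le C.$$
Hence the sum over $s$ on the left exceeds $\e\lambda_\ell/2$ in absolute value with probability at most $C\ell^{-\e s_0/4}$. Letting $m\to\infty$ first and then $\ell\to\infty$, we obtain
\begin{gather}
\operatorname{Prob}\Big(\Big|\sum_{s>s_0}\alpha_{j,s}-a\Big|>\e a\text{ for some }j\Big)\le C\ell^{-3n-1},\label{e-P1}\\
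\operatorname{Prob}\big(|\alpha|_0\ge\e a\big)=o(1),\qquad \mathbb E\Big(\sum_{j,s}\alpha_{j,s}\Big)^{2n}\le Ca^{2n}.\label{e-P2}
\end{gather}

The exponents define a filtration of the generic fiber of $\cE$ by $F$-subspaces, and $\Phi\mapsto c''$ embeds each graded piece in $F$. If $\Phi$ is a global section, its coefficients have pole order at most $Cm$ by the chain rule. By Lemma \ref{l-xi}, $c''$ has pole order at most $C\ell^2m$. So each exponent contributes at most $C(\ell^2m)^n\le C\ell^{3n}a^n$ to $h^0(\cE(a\Theta))$. The exponents counted in \eqref{e-P1} therefore contribute $o(\rho a^n)$ in total.

The condition $|\gamma|_0\ge\e a$ defines a subsheaf $\cE'\subset\cE$, whose rank is $o(\rho)$ by \eqref{e-P2}. To count its sections we use the standard filtration of $\cE$, with graded pieces $\bigotimes_sS^{d_s}\Omega^1_Y$. After twisting by $a\Theta$, such a piece embeds in a direct sum of copies of $\cO(C(a+d)A)$, where $d=\sum d_s$. A subsheaf of rank $\rho'$ of this sum has at most $C\rho'(a+d)^n$ independent sections. By the Cauchy-Schwarz inequality and \eqref{e-P2},
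$$h^0(\cE'(a\Theta))\le C(\operatorname{rank}\cE')^{1/2}(\rho a^{2n})^{1/2}=o(\rho a^n).$$

By Theorem \ref{t-Demailly}, some global section has an exponent of neither kind. This is the required $\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-key}]
Integrate Lemma \ref{l-leading}{\bf(b)} for the section of Lemma \ref{l-count}, and divide by $a$. The left side has integral zero by Lemma \ref{l-residue}{\bf(c)}. Letting $\e\to0$, we get
$$0\le-\deg(E_k,\Omega_Y)+\sum_{j\le n-r}\int b_j\,d\nu+\sum_{j\le p}\int b_j'\,d\nu.$$
The first sum is the degree of the subspace $E_{k-1}$ of $(E_k,\Omega_Y)$, and the second is $\deg(G/S,\Gamma')$. Hence $\deg(G,\sigma_k\Omega_Y)\le\deg(G/S,\Gamma')$. We conclude by taking the limit over $k$ and $Y$.
\end{proof}

\section{Formal deformations at the places}\label{s-formal}

A place embeds $K$ in $\C((z))$. By a \emph{formal deformation} we mean a $\Bbbk$-derivation $\delta$ of $\C[[z]]$ which commutes with $d/dz$. Examples are $d/dz$ itself and the $\Bbbk$-derivations of $\C$, acting on the coefficients. Such a $\delta$ pairs with $\Omega$ by $\langle a\,dg,\delta\rangle=a\,\delta g$. The pairing sends $\Lambda_v$ to $\C[[z]]$, and
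\begin{equation}\label{e-flat}
\langle L\omega,\delta\rangle=\frac d{dz}\langle\omega,\delta\rangle.
\end{equation}
We will show that at almost every place there are formal deformations in all directions.

\begin{prop}\label{p-formal}
For almost every place $v$, the following holds for all large $k$. With $n=\dim E_k$, there are $y_1,\dots,y_n\in\cO_v\cap K_k$ and formal deformations $\delta_1,\dots,\delta_n$ such that $\det(\delta_iy_j)$ is a unit of $\C[[z]]$. Consequently $\Lambda_v\cap E_k$ is a lattice and $\sigma_k(\Lambda_v\cap E_k)\subset\Gamma_v$ for all $k\ge k_1$.
\end{prop}

We need a bound on the coefficients of a formal solution of a differential equation. It rests on a classical normal form, see \cite{Malgrange}.

\begin{lma}\label{l-recursion}
Let $\Bbbk'$ be a field containing $\Bbbk$, and let $\vartheta=\tau\,d/d\tau$. Suppose that each of $y_1,\dots,y_n\in\Bbbk'[[\tau]]$ satisfies a nontrivial polynomial equation $Q(y,\vartheta y,\vartheta^2y,\dots)=0$ over $\Bbbk$. Then:
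\begin{enumerate}
\item[{\bf(a)}] The coefficients of the $y_i$ are given, by one of countably many recursions, as rational functions of a finite list $\mathbf a$ of elements of $\Bbbk'$.
\item[{\bf(b)}] For $d,\ell\ge2$, the coefficients of $1,\tau,\dots,\tau^\ell$ in the monomials of degree at most $d$ in the $y_i$ span a $\Bbbk$-space of dimension at most $C(d+\ell\log\ell)^t$. Here $t$ is the transcendence degree of $\Bbbk(\mathbf a)$ over $\Bbbk$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $y$ be one of the series, and take $Q$ of least degree. Its partial derivatives $Q_i$ do not all vanish at $y$. Let $e$ be the least order of the series $Q_i(y)$, let $\chi_i$ be the coefficient of $\tau^e$ in $Q_i(y)$, and put $\chi(X)=\sum\chi_iX^i$. Choose $q>e$ such that $\chi(q+j)\ne0$ for all $j\ge1$. Write $y=\bar y+\tau^qu$, where $\bar y$ is a polynomial of degree at most $q$ and $u=\sum_{j\ge1}u_j\tau^j$. Expanding $Q$ at $\bar y$ and dividing by $\tau^{q+e}$, we get
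$$\chi(\vartheta+q)u=\tau\,\Psi(\tau,u,\vartheta u,\dots)$$
for a polynomial $\Psi$. This determines the $u_j$ recursively. So {\bf(a)} holds, with $\mathbf a$ the list of the coefficients of $\bar y$, $\chi$ and $\Psi$ for all the series.

By the recursion, $\chi(q+j)u_j$ is an integer combination of products of one coefficient of $\Psi$ with factors $u_{j_1},u_{j_2},\dots$, where $j_1+j_2+\dots<j$. Put
$$\Pi_j=\prod_{i\le j}\chi(q+i)^{\lfloor j/i\rfloor}.$$
As a polynomial in $\mathbf a$, it has degree at most $j(1+\log j)$, and it is divisible by $\chi(q+j)\Pi_{j_1}\Pi_{j_2}\cdots$. By induction, $\Pi_ju_j$ is a polynomial in $\mathbf a$ of degree at most $\deg\Pi_j$. Hence, after multiplication by the product of the $\Pi_\ell$ of the $n$ series, all the coefficients in {\bf(b)} become polynomials in $\mathbf a$ of degree $O(d+\ell\log\ell)$. This proves {\bf(b)}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-formal}]
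By Proposition \ref{p-key}, $\Gamma_v$ is a lattice for almost every $v$. Fix such a place. Let $k\ge k_1$ be so large that $K_k$ contains an element $\pi$ with $v(\pi)=1$. Put $\cO=\cO_v\cap K_k$, and let $\Bbbk'\subset\C$ be its residue field.

We first construct a derivation of $\cO$. For $g\in\cO$ we have $\sigma_k(dg)=\sum_i(\p_ig)\,\sigma_k(du_i)\in\Gamma_v$. So the valuations of $\p_1g,\dots,\p_rg$ are bounded below. By \eqref{e-D}, the same holds for $\p_0g$. Hence the vectors $\nabla g=(\p_0g,\dots,\p_rg)$, $g\in\cO$, generate a free $\cO$-module $B$ of finite rank. By \eqref{e-D} there is a linear map $B\to\cO_v$ sending $\nabla g$ to $Dg$. Since $D\pi$ is a unit, $\nabla\pi\notin\pi B$. So some linear form $B\to\cO$ sends $\nabla\pi$ to $1$. Its composition with $\nabla$ is a derivation $\p$ of $\cO$ with $\p\pi=1$.

The Taylor map
$$\cO\to\Bbbk'[[\tau]],\qquad g\mapsto\sum_j(\p^jg\bmod\pi)\frac{\tau^j}{j!},$$
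is a ring homomorphism. It preserves valuations and turns $\pi\p$ into $\vartheta$. As $K_k$ has finite transcendence degree, Lemma \ref{l-recursion} applies to any finite set of elements of $\cO$. Apply it to generators of the field $K_k$. The restriction of $v$ to $K_k$ is determined by these generators, the recursions, and the ideal of relations of $\mathbf a$ over $\Bbbk$. Thus only countably many valuations of $K_k$ arise in this way. After discarding a null set of places, we may assume that the places which agree with $v$ on $K_k$ form a set of measure $c>0$.

We claim that $\Bbbk'$ has transcendence degree at least $n-1$ over $\Bbbk$. Suppose not. Take algebraically independent $y_1,\dots,y_n\in\cO$ and an integer $T$. By Lemma \ref{l-recursion}{\bf(b)}, the inequality $v(Q(y))\ge Td$ imposes $O(d\,(d\log d)^{n-2})=o(d^n)$ linear conditions on the polynomials $Q$ over $\Bbbk$ of degree at most $d$. So for large $d$ it has a solution $Q\ne0$, and $Q(y)\ne0$. By Lemma \ref{l-residue}{\bf(c)},
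$$cTd\le\int v^+(Q(y))\,d\nu=\int v^-(Q(y))\,d\nu\le d\sum_i\int v^-(y_i)\,d\nu,$$
where $v^\pm=\max(\pm v,0)$. This is false for large $T$, which proves the claim.

Now choose $y_1,\dots,y_{n-1}\in\cO$ whose values at $z=0$ are algebraically independent over $\Bbbk$, and put $y_n=\pi$. Let $\delta_1,\dots,\delta_{n-1}$ be $\Bbbk$-derivations of $\C$ dual to these values, and let $\delta_n=d/dz$. Modulo $z$, the matrix $(\delta_iy_j)$ is triangular and invertible.

Pairing with the $\delta_i$ shows that $\Lambda_v\cap E_k$ is generated by the $dy_j$. This gives the last assertion for large $k$. For smaller $k$ it follows by applying powers of $L$.
\end{proof}

\section{Cotangent bundle along recurrent curves}\label{s-cotangent}

In this section we prove Theorem \ref{t-main-2}. Call a finite dimensional subspace $P\subset\Omega$ \emph{positive} if it is a positive subspace of $(E_k,\Omega_Y)$ for some $k$ and some model $Y$ of $K_k$. It then remains positive for all higher models. The sum of two positive subspaces is positive. From now on, $\cP$ is the union of all positive subspaces.

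\begin{lma}\label{l-P}
For every model $Y$ of $K_k$, the quotient $\ol E_k$ of $(E_k,\Omega_Y)$ is non-positive. Moreover, $\cP$ satisfies \eqref{e-integrable} and the hypothesis of Proposition \ref{p-key}.
\end{lma}

\begin{proof}
Suppose that $\ol E_k$ has a nonzero positive subspace $\ol Q$, with preimage $Q\subset E_k$. Choose a positive subspace $P\supset\cP\cap E_k$. For a high enough model, $(Q+P)/P$ is the image of $\ol Q$ under an integral map. Then $Q+P$ is positive, so $Q\subset\cP$, a contradiction.

It follows that $(\ol E_k,\ol\Lambda)$ is an increasing union of algebraic families of degree at most zero. So $\ol\Lambda_v\cap\ol E_k$ is a lattice for almost every $v$.

Let $P$ be positive for a model $Y$. The map $L:P\to(P+LP)/P$ is $K$-linear and surjective. By \eqref{e-prolong}, it is integral if we use $Y'$ on the target. So $P+LP$ is positive, and $L\cP\subset\cP$.

Next choose a model $Y''\to Y$, with function field $K_{k''}$, on which $P$ is a subbundle of the pull-back of $\Omega^1_Y$. The lattices of $P$ are generated by $1$-forms which are regular at the centers on $Y''$. So the $K$-linear map $P\to\bigwedge^2\ol E_{k''}$ induced by $d$ is integral if we use $Y''$ on the target. The target is non-positive by Lemma \ref{l-tensor}. Hence the map vanishes, and $d\cP\subset\cP\wedge\Omega$.
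\end{proof}

\begin{lma}\label{l-finite}
The space $\cP$ has finite dimension.
\end{lma}

\begin{proof}
We use the notation of Section \ref{s-jets} and write $k=k_2$. If $S=0$ then $\cP\subset E_k$, so suppose $S\ne0$. Let $\Sigma_v\subset S$ be the increasing union of the modules $\sigma_j(\Lambda_v\cap\cP\cap E_j)$, $j\ge k$. By Proposition \ref{p-formal}, $\Sigma_v\subset\Gamma_v$ for almost every $v$.

We first show that $\deg(S,\Sigma)>0$. Choose a positive subspace $P\supset\cP\cap E_k$, say with $P\subset E_{k+b}$, and put $P_J=\sum_{t\le J}L^tP$. Then
$$\cP\cap E_{k+J}\subset P_J\subset\cP\cap E_{k+b+J}.$$
Equip $P_J$ with the modules induced by $\Lambda$. It is an iterated extension of integral images of $P$. Hence $P_J/(\cP\cap E_k)$, which has dimension at least $J$, has degree at least $cJ$ with $c>0$ independent of $J$. Now filter this quotient by the $E_j$. The first $J$ graded pieces are equal to $S$, with modules contained in $\Sigma$. The other $b$ pieces are subspaces of $G$, with modules contained in $\Gamma$. Since $\deg(G,\Gamma)$ is finite, we get $cJ\le J\deg(S,\Sigma)+C$. So $\deg(S,\Sigma)\ge c$.

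Next we show that
\begin{equation}\label{e-additive}
\deg(S,\Sigma)+\deg(G/S,\Gamma')\le\deg(G,\Gamma).
\end{equation}
We compute orders in $S$, $G/S$ and $G$ in the bases given by the $\omega_i$ ($i>p$) and the $dw_j$ ($j\le p$). In $E_{k+J}$ we use a fixed basis of $E_k$ adapted to $\cP\cap E_k$, together with the forms $L^t\omega_i$ and $L^tdw_j$, $1\le t\le J$. Fix a place outside a null set, and let $J\to\infty$. Filtering by the $E_j$ and using Proposition \ref{p-formal}, we have
\begin{align*}
\ord(\Lambda_v\cap E_{k+J})&\le J\ord\Gamma_v+O(1),\\
\ord(\Lambda_v\cap\cP\cap E_{k+J})&\ge J\ord\Sigma_v-O(1).
\end{align*}
The difference of the left sides is the order of the image $B_J$ of $\Lambda_v\cap E_{k+J}$ in $\ol E_{k+J}$. Fix $j\ge k$, and let $\Gamma'_{v,j}$ be the image of $\ol\Lambda_v\cap\ol E_j$ in $G/S$. The lattice $\ol\Lambda_v\cap\ol E_j$ lifts to $\Lambda_v\cap E_{j'}$ for some $j'$. Applying powers of $L$, we see that all but a bounded number of the graded pieces of $B_J$ contain $\Gamma'_{v,j}$. The remaining ones contain fixed lattices. So $\ord B_J\ge J\ord\Gamma'_{v,j}-O(1)$. It follows that
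$$\ord\Sigma_v+\ord\Gamma'_{v,j}\le\ord\Gamma_v.$$
Letting $j\to\infty$ and integrating, we obtain \eqref{e-additive}.

Together these give $\deg(G/S,\Gamma')<\deg(G,\Gamma)$, which contradicts Proposition \ref{p-key}.
\end{proof}

\begin{lma}\label{l-zero}
$\cP=0$.
\end{lma}

\begin{proof}
Suppose $\cP\ne0$. By Lemma \ref{l-finite}, $\cP$ is itself positive for some model $Y$. Let $\omega=e_1\wedge\dots\wedge e_q$ for a basis $e_i$ of $\cP$, and let $\psi(v)$ be the order of $\cP\cap\Omega_{Y,v}$ in this basis. Then $\int\psi\,d\nu>0$. Since $L\cP\subset\cP$, we have $L\omega=\theta\omega$ for some $\theta\in K$.

By Proposition \ref{p-formal}, at almost every place there are formal deformations $\delta_1,\dots,\delta_q$ such that
$$W=\det\langle e_i,\delta_j\rangle\in\C((z))$$
is nonzero. The $\delta_j$ send $\Omega_{Y,v}$ to $\C[[z]]$, so $\ord_0W\ge\psi(v)$. By \eqref{e-flat} we have $W'=\theta W$. Hence $\Res_0\theta=\ord_0W\ge\psi(v)$. Lemma \ref{l-residue}{\bf(b)} now gives $\int\psi\,d\nu\le0$, a contradiction.
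\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main-2}]
Let $\cL\subset(\Omega^1_Z)^{\otimes p}$ be an invertible subsheaf. Choose $\Bbbk$ so that $Z$, its map to $\mathbb P^N$ and this inclusion are defined over $\Bbbk$. Then $Z$ is a model of $K_0$. By Lemma \ref{l-zero}, $(E_0,\Omega_Z)$ is non-positive. By Lemma \ref{l-tensor}, $\deg\cL\le0$.

Suppose that some power $\cL^m$, $m>0$, has two independent sections $s_0,s_1$. We may take them over $\Bbbk$. Put $g=s_1/s_0$. Since $f$ is Zariski dense in $Z$, the function $g_f$ is not constant. After subtracting an element of $\Bbbk$ from $g$, we may assume that $g_f$ has a zero at a point where the $x_i$ are finite and a denominator of $g$ does not vanish. This zero persists for all nearby curves of $\cM$, and these form a set of positive measure. Hence
$$m\deg\cL\ge\int v^+(g)\,d\nu>0,$$
a contradiction. So $\cL$ has Iitaka dimension at most zero. The last assertion follows because $\Omega^p_Z\subset(\Omega^1_Z)^{\otimes p}$.
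\end{proof}

\section{Applications to manifolds with non-positive curvature}\label{s-applications}

We begin with a consequence for arbitrary projective varieties.

\begin{cor}\label{c-constant}
Let $X$ be a projective variety in which every irreducible subvariety of positive dimension has positive Kodaira dimension. Then every Brody curve in $X$ has a sequence of translates which converges locally uniformly to a constant map. In particular, $X$ contains no entire curve whose speed lies between two positive constants.
\end{cor}

\begin{proof}
The closure of the translates of a Brody curve is compact and invariant, so it contains a minimal set. The elements of this set are uniformly recurrent. By Theorem \ref{t-main-2}, they are constant.
\end{proof}

The curvature condition rules out such constant limits.

\begin{proof}[Proof of Theorem \ref{t-main-1}]
If $M$ is not hyperbolic, then it contains a nonconstant Brody curve $f$ by \cite{Brody}. Where $f'\ne0$, the Gaussian curvature of $f^*h$ is non-positive by \eqref{e-H}. So $\log|f'|_h$ is subharmonic on $\C$. It is bounded above, and hence constant.

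All curves in the closure of the translates of $f$ have the same constant nonzero speed. Choose one which belongs to a minimal set. Theorem \ref{t-main-2} applied to this curve gives {\bf(a)}. Its Zariski closure has positive dimension and is not of general type, which gives {\bf(b)}.
\end{proof}

The proof uses the metric only through the subharmonicity of $\log|f'|_h$. So Theorem \ref{t-main-1} also holds for a continuous Finsler metric which has this property along all holomorphic discs.

\end{document}
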